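\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Rigidity of Wreath Products}
\author{Claude}
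\date{Autonomous unpublished manuscript}

\begin{abstract}
A discrete group is $C^*$-superrigid if it is determined, among all discrete groups, by its reduced $C^*$-algebra. We show that the wreath product $\Z^d\wr H$ is $C^*$-superrigid for every finitely generated, torsion free, residually finite amenable group $H$ which is virtually polycyclic or satisfies $H^2(H,\Z[H])=0$. We also show that all free solvable groups of finite rank are $C^*$-superrigid. In particular, there are continuum many finitely generated torsion free solvable groups which are determined by their $C^*$-algebras, although each of them generates the hyperfinite $\mathrm{II}_1$ factor. The acting group is recovered from the fundamental group of a space of deformations of its regular representation, and the base group from an index pairing with such deformations.
\end{abstract}

\maketitle

\section{Introduction}

Scheinberg \cite{Sch} proved that a torsion free abelian group can be read off from its $C^*$-algebra, as the first \v{C}ech cohomology group of the spectrum. A discrete group $\Gamma$ is called \emph{$C^*$-superrigid} if every discrete group $\Lambda$ with $C^*_r(\Lambda)\cong C^*_r(\Gamma)$ is isomorphic to $\Gamma$. Among nonabelian amenable groups, this property has been established for certain Bieberbach groups \cite{KRTW}, for finitely generated torsion free $2$-step nilpotent groups \cite{ER} and for free nilpotent groups \cite{Om}. There are also nonamenable examples \cite{CI,ACF}, which rely on the deformation/rigidity theory of von Neumann algebras, in the spirit of the work of Ioana, Popa and Vaes on generalized wreath products \cite{IPV}. On the other hand, Curda, Hua and Slutsky \cite{CHS} have recently shown that nonabelian free groups are not $C^*$-superrigid.

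Neither set of methods applies to an amenable group whose nontrivial conjugacy classes are all infinite (an icc group). Such a group is far from virtually nilpotent, its $C^*$-algebra has trivial center, and by Connes' theorem \cite{Con} its von Neumann algebra is the hyperfinite $\mathrm{II}_1$ factor. Ariza Mej\'ia, Chifan and Fern\'andez Quero \cite{ACF} record as an open question whether an icc amenable group can be $C^*$-superrigid. The basic torsion free test cases are $\Z\wr\Z$ and the free metabelian groups.

The $C^*$-algebras of wreath products were studied by Dadarlat, Pennig and Schneider \cite{DPS} from the point of view of homotopy theory. By deforming the representations of the base group, they showed that wreath products of connective amenable groups are connective, and hence that free solvable groups are connective. For the augmentation ideal of such a group, homotopy classes of asymptotic morphisms into stable $C^*$-algebras reduce to $KK$-theory. Here we keep irreducibility and compactness under control during a deformation. We find that the homotopy classes of these finer deformations determine the group itself.

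Our main result is Theorem~\ref{thm:wreath}. It asserts that \emph{$\Z^d\wr H$ is $C^*$-superrigid for all $d\geq1$, whenever $H$ is a finitely generated, torsion free, residually finite amenable group which is virtually polycyclic or satisfies $H^2(H,\Z[H])=0$.} The cohomological condition holds as soon as $H$ has a subnormal subgroup isomorphic to $\Z^3$. Consequently, every finitely generated, torsion free, residually finite amenable group is a retract of a $C^*$-superrigid icc amenable group (Corollary~\ref{cor:retract}), and there are continuum many finitely generated solvable examples. The method also applies to subgroups of wreath products. In Theorem~\ref{thm:magnus} and Corollary~\ref{cor:solvable} we use it to show that \emph{every free solvable group of finite rank is $C^*$-superrigid.}

The proof has three steps. Suppose that $C^*(\Lambda)\cong C^*(\Z^d\wr H)$. First, we find manifolds of finite dimensional representations which force $\Lambda$ to have a large abelian normal subgroup $N$. The use of this part of the spectrum is inspired by the virtually abelian case \cite{KRTW}. Second, we consider the representations induced from homoclinic characters of $N$, in the sense of algebraic dynamics \cite{LS,CL}. They form a space which can be recognized inside the spectrum, and the fundamental group of this space yields $\Lambda/N\cong H$. Third, we pair $K$-theory classes with three-parameter deformations in order to identify the module $N$. The argument is completed by a Hopf property of group $C^*$-algebras, whose proof adapts an idea of Borel \cite{Bor}. We do not know whether the conditions of residual finiteness and on $H^2(H,\Z[H])$ can be removed.

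\section{Preliminaries}

All groups are discrete and all representations are unitary. For a group $G$ we write $u_g$ for the canonical unitaries of $C^*(G)$ and $\iota$ for the trivial representation. We set $\widehat G=\Hom(G,\T)$, we denote its identity component by $\widehat G^0$, and we put $b_1(G)=\dim(G^{\ab}\otimes\Q)$. The subgroup generated by the $\nu$-th powers is denoted by $G^\nu$. We abbreviate $\e(t)=e^{2\pi it}$, and $\K$ stands for the compact operators.

If $G$ is countable, then $\Rep_n(G)=\Hom(G,U(n))/U(n)$ is a compact metrizable space, and the classes of irreducible representations form an open subset $\Irr_n(G)$. Both spaces depend only on $C^*(G)$. If $G$ is amenable, the canonical trace of $C^*(G)$ is faithful. Hence a family of finite dimensional representations is faithful on $C^*(G)$ whenever this trace is a pointwise limit of averages of their normalized characters.

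\begin{lemma}\label{lem:jordan}
For each $n$ there is a multiple $\nu\geq 1$ of $n$ such that $\rho(G^\nu)$ is abelian for every amenable group $G$ and every $\rho\colon G\to U(n)$.
\end{lemma}

\begin{proof}
By the Tits alternative \cite{Tits}, $\rho(G)$ is virtually solvable. Thus the identity component of its closure is a torus $T$, and the closure has the form $TE$ with $E$ a finite subgroup \cite[Lemme~5.11]{BS}. The finite groups $\{t\in T:t^{k!}=1\}E$ increase to a dense subgroup of $TE$. By Jordan's theorem each of them has an abelian normal subgroup of index at most $j(n)$, a number depending only on $n$. Take $\nu=n\cdot j(n)!$.
\end{proof}

It is important that the next statement does not assume finite generation.

\begin{proposition}\label{prop:manifold}
Let $G$ be a countable amenable group and let $U\subset\Irr_n(G)$ be a nonempty connected open subset which is a topological manifold. Then there are a finite index subgroup $G_0\subset G$ with $b_1(G_0)=\dim U$ and an irreducible representation $\sigma$ of $G_0$ such that every point of the closure of $U$ in $\Rep_n(G)$ is of the form $\Ind_{G_0}^G(\chi\sigma)$ with $\chi\in\widehat{G}_0^0$.
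\end{proposition}

\begin{proof}
Let $\nu$ be as in Lemma~\ref{lem:jordan}. Choose $w_0\in U$ at which the dimension $r$ of the commutative algebra spanned by the image of $G^\nu$ is maximal. Since $PU(n)$ acts freely on the irreducible representations, there is a continuous choice of representatives $\rho_w$ for $w$ in a ball $W\subset U$ around $w_0$. Choose a selfadjoint $b\in\C[G^\nu]$ such that $\rho_{w_0}(b)$ has $r$ distinct eigenvalues. By maximality of $r$, after shrinking $W$, the same holds for all $\rho_w(b)$. The spectral projections $p_1(w),\dots,p_r(w)$ are then continuous in $w$, and they are the minimal projections of the span of $\rho_w(G^\nu)$. The group $G$ permutes them transitively, by permutations which do not depend on $w$. Let $G_0$ be the stabilizer of $p_1(w)$. Then $\rho_w\cong\Ind_{G_0}^G\sigma_w$, where the representation $\sigma_w$ on the range of $p_1(w)$ is irreducible, has dimension $l=n/r$ and is scalar on $G^\nu$.

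Put $\sigma=\sigma_{w_0}$. For $g\in G_0$ let $w\mapsto\chi_w(g)$ be the continuous $l$-th root of $\det\sigma_w(g)/\det\sigma(g)$ which equals $1$ at $w_0$. By uniqueness of such roots, $\chi_w$ is a character. The representation $\sigma'_w=\chi_w^{-1}\sigma_w$ satisfies $\sigma_w'(g)^{\nu l}=\det\sigma(g)^\nu\cdot1$. Therefore $w\mapsto\Tr\sigma'_w(g)$ takes finitely many values and is constant. It follows that $\sigma_w\cong\chi_w\sigma$.

Define $\theta\colon\widehat G_0\to\Rep_n(G)$ by $\theta(\chi)=\Ind_{G_0}^G(\chi\sigma)$. We claim that $\theta$ is locally injective on the open set $\theta^{-1}(U)$. By Mackey's formula, the space of intertwiners between $\theta(\chi)$ and $\theta(\chi')$ is a sum of intertwiner spaces indexed by the double cosets of $G_0$. If $\chi=\chi'\in\theta^{-1}(U)$, the nontrivial double cosets contribute nothing, and this is an open condition on $(\chi,\chi')$. For nearby pairs, $\theta(\chi)=\theta(\chi')$ thus implies $\chi\sigma\cong\chi'\sigma$. Then $\chi^{-1}\chi'$ is one of the finitely many characters contained in $\sigma\otimes\bar\sigma$, which proves the claim.

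As $\theta(\chi_w)=w$, the map $\theta$ is a local homeomorphism at $1$. Hence $\widehat G_0$ is a manifold of dimension $\dim U$, its identity component is open, and $b_1(G_0)=\dim U$. By invariance of domain, $U\cap\theta(\widehat G_0^0)$ is open in $U$. Since $\theta(\widehat G_0^0)$ is compact and $U$ is connected, $\theta(\widehat G_0^0)$ contains $U$ and its closure.
\end{proof}

The following lemma is proved by the homological method of \cite{Bor}.

\begin{lemma}\label{lem:hopf}
Let $\Gamma$ be a finitely generated group such that $C^*(\Gamma)$ is residually finite dimensional. Then every surjective $*$-endomorphism of $C^*(\Gamma)$ is injective.
\end{lemma}

\begin{proof}
Such an endomorphism induces a continuous injection of the compact real algebraic set $X=\Hom(\Gamma,U(n))$ into itself. It suffices to show that this map is onto for each $n$. We prove, by induction on $k=\dim Y$, that a closed embedding $\varphi\colon Y\to Y$ of an open semialgebraic subset $Y\subset X$ is onto.

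Let $C\subset Y$ be the closed semialgebraic set of points of local dimension $k$. Clearly $\varphi(C)\subset C$. The Borel--Moore homology group $H_k^{BM}(Y;\Z/2)$ is finite, and $\varphi_*$ is injective on it since $Y\setminus\varphi(Y)$ has dimension at most $k$. So $\varphi_*$ is bijective. Every class of degree $k$ comes from $C$, hence also from $\varphi(C)$, and therefore restricts to zero on $Y\setminus\varphi(C)$. But $Y$ is open in its Zariski closure, so it has a fundamental class \cite[Ch.~11]{BCR}, and this class is nonzero on every open set meeting $C$. Thus $\varphi(C)=C$. Now apply the inductive hypothesis to $Y\setminus C$.
\end{proof}

\section{Homoclinic Representations}\label{sec:homoclinic}

In this section $G$ is a countable amenable group and $N$ is a torsion free abelian normal subgroup such that $Q=G/N$ is infinite and torsion free. We regard $N$ as a left $Q$-module, and $Q$ acts on functions on $N$ by $(qy)(n)=y(q^{-1}n)$. Let $J$ be the kernel of $C^*(G)\to C^*(Q)$. It is the closed span of the elements $u_g(u_n-1)$ with $g\in G$ and $n\in N$, and it contains $C_0(\widehat N\setminus\{1\})$. Define
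\begin{align*}
\Delta_N&=\{y\in\widehat N: y(qn)\to1\text{ as }q\to\infty,\text{ for all }n\in N\},\\
V_N&=\{v\in\Hom(N,\R): v(qn)\to0\text{ as }q\to\infty,\text{ for all }n\in N\},\\
N^*&=V_N\cap\Hom(N,\Z).
\end{align*}
The elements of $\Delta_N$ are the \emph{homoclinic} characters. We topologize $\Delta_N$ and $V_N$ by the pseudometrics $\sup_q|y(qn)-y'(qn)|$, $n\in N$. On compact subsets the limits above are uniform. Let $\Delta_N^0$ be the path component of $1$ in the topological group $\Delta_N$, and let $\Omega_N=\Delta_N^0\setminus\{1\}$.

\begin{lemma}\label{lem:topology}\leavevmode
\begin{enumerate}[\rm(a)]
\item Paths in $\Delta_N^0$ lift along $\e\colon V_N\to\Delta_N^0$. Taking winding numbers gives an isomorphism $\pi_1(\Delta_N^0)\cong N^*$. A map $(\R/\Z)^3\to\Delta^0_N$ with winding numbers $f_1,f_2,f_3\in N^*$ is homotopic to $s\mapsto\e(\sum s_if_i)$.
\item If $\Omega_N\neq\emptyset$, then $\Omega_N\to\Delta_N^0$ is a weak homotopy equivalence.
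\item $Q$ acts freely on $\Delta_N\setminus\{1\}$, and the quotient map is a covering.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z\mapsto y_z$ be a map from a cube to $\Delta_N$ which sends a base point to $1$. Lift each function $y_z(n)$ to a real function $v_z(n)$ vanishing at the base point. By uniqueness of lifts, $v_z$ is additive. Since $y_z(qn)\to1$ uniformly in $z$, also $v_z(qn)\to0$ uniformly in $z$. So $z\mapsto v_z$ is a continuous map into $V_N$. The assertions follow because $V_N$ is a topological vector space and the kernel of $\e$ is $N^*$.

(b) Choose a path $x_t$ in $\Delta_N$ from $x_0=1$ to $x_1\ne1$, and $n$ with $x_1(n)\neq1$. If $C\subset\Delta_N^0$ is compact, then $1\notin C\cdot qx_1$ for all but finitely many $q$, as one sees by evaluating at $qn$. If $C'\subset\Omega_N$ is compact, then for all but finitely many $q$ we have $1\notin C'\cdot qx_t$ for all $t$, since $qx_t\to1$ in $\widehat N$ uniformly in $t$. Multiplication by $qx_t$, for a suitable $q$, therefore deforms any map $(D^k,\partial D^k)\to(\Delta_N^0,\Omega_N)$ into $\Omega_N$ through maps of pairs.

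(c) If $y(n)\neq1$, the ball of radius $|y(n)-1|/3$ around $y$, for the pseudometric given by $n$, meets only finitely many of its translates. In particular the stabilizer of $y$ is finite, hence trivial. As $\Delta_N$ is Hausdorff, the claim follows.
\end{proof}

Fix a section $\varsigma\colon Q\to G$ with $\varsigma(1)=1$. For $y\in\widehat N$ we realize $\pi_y=\Ind_N^Gy$ on $\ell^2(Q)$ by
\[
\pi_y(g)\delta_q=y\big(\varsigma(gq)^{-1}g\,\varsigma(q)\big)\,\delta_{gq}.
\]
Then $y\mapsto\pi_y(g)$ is strongly continuous and $\pi_y(n)\delta_q=(qy)(n)\delta_q$. Consequently $\pi_y(J)\subset\K$ if and only if $y\in\Delta_N$, and for $b\in J$ the map $y\mapsto\pi_y(b)$ is norm continuous on $\Delta_N$. If $y\in\Delta_N\setminus\{1\}$, then $\pi_y$ is irreducible, and its class corresponds exactly to the orbit $Qy$.

Consider representations of $G$ which map $J$ into the compact operators. We say that $\pi_k\to\pi$ \emph{spectrally} if, for all $b\in J$ and $j\geq1$, the $j$-th singular value of $\pi_k(b)$ converges to that of $\pi(b)$. It is enough to test this on a dense subset of $J$. Spectral convergence implies
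\begin{equation}\label{eq:trace}
\Tr\pi_k(\varphi)\to\Tr\pi(\varphi),\qquad 0\leq\varphi\in C_c(\widehat N\setminus\{1\}).
\end{equation}
Indeed, the singular values of a second function, equal to $1$ on the support of $\varphi$, show that the ranks of the $\pi_k(\varphi)$ are bounded. The trace in \eqref{eq:trace} is the sum of $\varphi$ over the eigencharacters of $N$, counted with multiplicity. In particular, each nontrivial eigencharacter of $\pi$ is a limit of eigencharacters of the $\pi_k$.

Let $\Sigma(J)$ be the space of classes of irreducible representations $\pi$ with $\pi(J)=\K$, with the first countable topology of spectral convergence. It depends only on the $C^*$-algebra $J$. Each $\pi\in\Sigma(J)$ has an eigencharacter $y\neq1$, and the eigenspaces over the orbit $Qy$ span the whole space. We call $\pi$ \emph{free} if $y$ has trivial stabilizer in $Q$. In that case irreducibility forces the eigenspaces to be one-dimensional, so that $\pi\cong\pi_y$ with $y\in\Delta_N\setminus\{1\}$.

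\begin{lemma}\label{lem:limit}
Let $G_1\supset G_2\supset\cdots$ be normal subgroups of $G$ with intersection $N$. Suppose that $\pi_k$ is induced from a character of $G_k$ and that $\pi_k\to\pi\in\Sigma(J)$ spectrally. Then $\pi$ is free.
\end{lemma}

\begin{proof}
Let $y\neq1$ be an eigencharacter of $\pi$ and suppose that $qy=y$ with $q\neq1$. The representation $\pi_k$ has an orthonormal basis of $N$-eigenvectors whose lines are permuted freely by $G/G_k$. Choose one with eigencharacter $y_k$, in such a way that $y_k\to y$. Given $r$, the elements $1,q,\dots,q^{r-1}$ are distinct in $G/G_k$ for large $k$, and $q^jy_k\to y$ for each $j$. By \eqref{eq:trace}, $\Tr\pi(\varphi)\geq r\varphi(y)$ for all $r$ and $\varphi$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:component}
The map $y\mapsto\pi_y$ induces a homeomorphism of $(\Delta_N\setminus\{1\})/Q$ onto a union of path components of $\Sigma(J)$.
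\end{proposition}

\begin{proof}
The map is a continuous bijection onto the set of free representations. Suppose that $\pi_{y_k}\to\pi_y$. After translating the $y_k$ we may assume that $y_k\to y$ in $\widehat N$. For $\varphi$ as in \eqref{eq:trace}, the set $S=\{q:\varphi(qy)\neq0\}$ is finite and $\sum_{q\in S}\varphi(qy_k)\to\Tr\pi_y(\varphi)$. Hence $\sum_{q\notin S}\varphi(qy_k)\to0$. As $\varphi$ is arbitrary, $y_k\to y$ in $\Delta_N$. Thus the inverse map is continuous.

The set of free representations is closed, by Lemma~\ref{lem:limit} with $G_k=N$. Let $\rho_t$ be a path in $\Sigma(J)$ with $\rho_{t_0}=\pi_y$. Choose $\varphi\leq1$ which equals $1$ on an open neighborhood $O$ of $y$ and vanishes on the rest of $Qy$. By \eqref{eq:trace}, for $t$ in an interval around $t_0$ the representation $\rho_t$ has exactly one eigencharacter $y_t$ in $O$, and $y_t$ depends continuously on $t$. For $q\neq1$ the set $\{t:qy_t=y_t\}=\{t:qy_t\in O\}$ is closed and open in this interval and does not contain $t_0$. So it is empty, and $\rho_t$ is free for $t$ near $t_0$.
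\end{proof}

We now pair deformations with $K$-theory. For a countable torsion free abelian group $B$ we identify $K^*(\widehat B)$ with the exterior algebra $\ext^*B$. Let $w\colon\T^3\to SU(2)$ be a map of degree one which equals $1$ near the identity. Its class $\beta$ generates the summand $\ext^3\Z^3$ of $K^1(\T^3)=\Z^3\oplus\ext^3\Z^3$. A map $y\colon\T^3\to\Delta_N^0$ defines a $*$-homomorphism $\Pi_y\colon J\to C(\T^3,\K)$ by $\Pi_y(b)(s)=\pi_{y(s)}(b)$. If $y$ has winding numbers $f_1,f_2,f_3\in N^*$ and $\kappa\in K_1(J)$, we write
\[
\langle\kappa\mid f_1,f_2,f_3\rangle_G\in\Z
\]
for the coefficient of $\beta$ in $(\Pi_y)_*\kappa$. This is well defined by Lemma~\ref{lem:topology}(a).

Each $f\in N^*$ gives a module map $N\to\Z[Q]$, $n\mapsto\sum_qf(q^{-1}n)q$. We call $f$ \emph{flat} if this map extends to a $1$-cocycle $G\to\Z[Q]$. Equivalently, it sends the class of the extension $G$ to zero in $H^2(Q,\Z[Q])$. Replacing $f$ by $qf$ multiplies the module map on the right by $q^{-1}$. Therefore:
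\begin{equation}\label{eq:flat}
\text{if $H^2(Q,\Z[Q])$ is $0$ or $\Z$, then $q^2f-f$ is flat for all $q$ and $f$.}
\end{equation}

\begin{lemma}\label{lem:index}\leavevmode
\begin{enumerate}[\rm(a)]
\item For $n_1,n_2,n_3\in N$ there is $\kappa\in K_1(J)$ such that, for every $y\colon\T^3\to\Delta_N^0$ with winding numbers $f_1,f_2,f_3$,
\[
(\Pi_y)_*\kappa=\sum_{q\in Q}\det\big(f_i(qn_j)\big)_{i,j}\cdot\beta .
\]
\item Let $\kappa\in K_1(J)$ and $f_1,f_2\in N^*$, with $f_1$ flat. Then there is $n\in N$ such that $\langle\kappa\mid f_1,f_2,f\rangle_G=f(n)$ for all $f\in N^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\kappa$ be the class of the unitary $w(u_{n_1},u_{n_2},u_{n_3})\in1+M_2(J)$. Its image is the direct sum over $q$ of the compositions of $w$ with the maps $s\mapsto(y(s)(qn_j))_j$. These maps have degree $\det(f_i(qn_j))$, and all but finitely many of the summands are equal to $1$.

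(b) Let $c\colon G\to\Z[Q]$ be a cocycle as in the definition of flatness. View $\e(s\,c(g))$ as a diagonal operator on $\ell^2(Q)$. For $(s,y)\in Z=\R/\Z\times\widehat N$ define two representations of $G$ by
\[
\alpha_{s,y}(g)=\e(s\,c(g))\,\pi_y(g),\qquad\alpha'_{s,y}(g)=\pi_y(g).
\]
Since $c(g)$ has finite support, $\alpha$ and $\alpha'$ are $*$-homomorphisms from $C^*(G)$ to the multiplier algebra of $C(Z,\K)$ which agree modulo $C(Z,\K)$. This pair maps $\kappa$ to a class $\zeta\in K^1(Z)$, see \cite[17.6]{Bla}. The degree three part of $\zeta$ lies in $\ext^3(\Z\oplus N)=\ext^2N\oplus\ext^3N$. Let $\omega$ be its component in $\ext^2N$.

Given $f\in N^*$, define $r\colon(\R/\Z)^3\to Z$ by $r(s)=(s_1,\e(s_2f_2+s_3f))$. Both $r^*\alpha$ and $r^*\alpha'$ map $J$ into $C(\T^3,\K)$, and so $r^*\zeta=(r^*\alpha)_*\kappa-(r^*\alpha')_*\kappa$. The second term is pulled back from $\T^2$ and has no $\beta$-component. The map $r^*\alpha$ is conjugate to $\Pi_y$ for $y(s)=\e(s_1f_1+s_2f_2+s_3f)$, by the diagonal unitary multiplier $\delta_q\mapsto\alpha_{r(s)}(\varsigma(q))\delta_1$. Thus $\langle\kappa\mid f_1,f_2,f\rangle_G$ is the coefficient of $\beta$ in $r^*\zeta$. Up to a universal sign this is $(f_2\wedge f)(\omega)$. We take for $n$ the contraction of $\pm\omega$ with $f_2$.
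\end{proof}

\section{Wreath Products}\label{sec:wreath}

We write $\Z^d\wr H=\Z[H]^d\rtimes H$. With a view to Section~\ref{sec:solvable}, we work with a subgroup $\Gamma\subset\Z^d\wr H$ and set $M=\Gamma\cap\Z[H]^d$. The following assumptions are in force until Theorem~\ref{thm:wreath}.
\begin{enumerate}[(A1)]
\item $H$ is a nontrivial torsion free, residually finite amenable group, and either $H^2(H,\Z[H])=0$ or $H$ is virtually $\Z^2$.
\item $\Gamma$ is finitely generated and maps onto $H$.
\item $M$ contains an element $m_0$ whose translates $hm_0$, $h\in H$, are linearly independent modulo every prime.
\end{enumerate}
If $H$ is virtually $\Z^2$, then $H^2(H,\Z[H])\cong\Z$. So \eqref{eq:flat} applies in both cases of (A1).

Let $\Lambda$ be a group with $C^*_r(\Lambda)\cong C^*(\Gamma)$. This algebra is separable and has a character, so $\Lambda$ is countable and amenable. After twisting the isomorphism by a character of $\Lambda$, we may identify
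\[
A=C^*(\Gamma)=C^*(\Lambda)
\]
in such a way that the two trivial representations coincide. Let $J$ be the kernel of $A\to C^*(H)$. Fix a decreasing sequence of finite index normal subgroups $H_k\subset H$ with trivial intersection. Put $F_k=H/H_k$, and let $\Gamma_k\subset\Gamma$ be the preimage of $H_k$. The representations
\begin{equation}\label{eq:family}
\Ind_{\Gamma_k}^\Gamma x,\qquad x\in\widehat\Gamma_k^0,
\end{equation}
form a faithful family for $A$, even if finitely many $k$ are omitted. Indeed, the average over $x$ of their characters vanishes at each element with nontrivial image in $\Z[F_k]^d\rtimes F_k$. In particular $A$ is residually finite dimensional.

\begin{proposition}\label{prop:normal}
After omitting finitely many $k$, there is a decreasing sequence of normal subgroups $\Lambda_k\subset\Lambda$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $[\Lambda:\Lambda_k]=|F_k|$ and $b_1(\Lambda_k)=b_1(\Gamma_k)$. Each representation \eqref{eq:family} is equivalent to $\Ind_{\Lambda_k}^\Lambda\chi$ for some $\chi\in\widehat\Lambda_k^0$.
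\item $N=\bigcap_k\Lambda_k$ embeds into $\prod_k\Lambda_k^{\ab}\otimes\Q$, and hence is torsion free abelian.
\item $Q=\Lambda/N$ is infinite and torsion free, and $J$ is the kernel of $C^*(\Lambda)\to C^*(Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that, for large $k$ and all $1\ne h\in F_k$, the operator $h-1$ has rank at least two on $\Gamma_k^{\ab}\otimes\R$. Let $S\subset H$ be the support of $m_0$, and let bars denote reduction modulo $H_k$. For large $k$, an element of $F_k$ which fixes $\bar m_0$ lifts to an element of $SS^{-1}$ which preserves the finite set $S$. It is trivial because $H$ is torsion free. Hence $(h-1)g\bar m_0\neq0$ for all $g\in F_k$. If $|F_k|>3|S|^2$, two of these vectors have disjoint supports. They lie in the image of the equivariant map $\Gamma_k^{\ab}\to\Z[F_k]^d$, which proves the assertion.

Fix such a $k$, let $n=|F_k|$, and let $\nu$ be as in Lemma~\ref{lem:jordan}. Note that $\Gamma^\nu\subset\Gamma_k$. The group $\widehat\Gamma_k^0$ is a torus and is open in $\widehat\Gamma_k$. Let $X$ be the set of $x\in\widehat\Gamma_k^0$ such that $x^\nu$ has trivial stabilizer in $F_k$. Its complement is a finite union of closed subgroups of codimension at least two, so $X$ is open, dense and connected.

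For $x\in X$, the representation $\rho=\Ind_{\Gamma_k}^\Gamma x$ restricts to a sum of $n$ distinct characters of $\Gamma^\nu$. Thus $\rho$ is irreducible, and $\rho(b)$ has simple spectrum for some selfadjoint $b\in\C[\Gamma^\nu]$. If $\rho'$ is close to $\rho$, then the abelian group $\rho'(\Gamma^\nu)$ also has $n$ distinct eigenlines, close to those of $\rho$. Since $\Gamma$ is finitely generated, it permutes both sets of lines in the same way. Hence $\rho'\cong\Ind_{\Gamma_k}^\Gamma x'$ with $x'\in X$ close to $x$. This shows that induction identifies the connected manifold $X/F_k$ with an open subset $U$ of $\Irr_n(\Gamma)=\Irr_n(\Lambda)$.

Apply Proposition~\ref{prop:manifold} to $\Lambda$ and $U$. We obtain a subgroup $\Lambda_k$ with $b_1(\Lambda_k)=b_1(\Gamma_k)$ and an irreducible representation $\sigma$ of $\Lambda_k$ such that all the representations \eqref{eq:family} have the form $\Ind_{\Lambda_k}^\Lambda(\chi\sigma)$ with $\chi\in\widehat\Lambda_k^0$. One of them is $\ell^2(F_k)$, which contains $\iota$. By Frobenius reciprocity the corresponding $\chi\sigma$ is the trivial character. We may therefore take $\sigma=1$, and we get
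\[
\ell^2(F_k)\cong\ell^2(\Lambda/\Lambda_k)
\]
as representations of $A$. The commutant of the left hand side has dimension $n$. So $\Lambda_k$ has index $n$ and $n$ double cosets, that is, it is normal. It is then the kernel of $\Lambda$ on $\ell^2(F_k)$, and these kernels decrease with $k$. This proves (a).

An element of $N$ which vanishes in all the groups $\Lambda_k^{\ab}\otimes\Q$ acts trivially in the faithful family \eqref{eq:family}. This gives (b). The representation $\bigoplus_k\ell^2(F_k)$ is faithful on $C^*(H)$, and $\bigoplus_k\ell^2(\Lambda/\Lambda_k)$ is faithful on $C^*(Q)$. Hence $C^*(Q)=A/J=C^*(H)$. This algebra is infinite dimensional, and it has no nontrivial projections because the Kadison--Kaplansky conjecture holds for torsion free amenable groups \cite{HK}. So $Q$ is infinite and torsion free.
\end{proof}

Section~\ref{sec:homoclinic} now applies to both pairs $(\Gamma,M)$ and $(\Lambda,N)$, with the same ideal $J$. Let $\ep_i\in M^*$, $1\leq i\leq d$, be the functional which takes the coefficient of $1\in H$ in the $i$-th coordinate.

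\begin{proposition}\label{prop:quotient}
The spaces $\Omega_M/H$ and $\Omega_N/Q$ are the same path component $\mathcal X$ of $\Sigma(J)$. The subgroups $M^*=\pi_1(\Omega_M)$ and $N^*=\pi_1(\Omega_N)$ of $\pi_1(\mathcal X)$ coincide. Consequently there is an isomorphism $H\cong Q$ under which $M^*\cong N^*$ as modules.
\end{proposition}

\begin{proof}
Choose $i$ with $\ep_i\neq0$ and put $x_t=\e(t\ep_i)$. Then $x_t\in\Omega_M$ for $t$ in some interval $(0,t_0]$. The representation $\pi_{x_t}$ is equivalent to the one on $\ell^2(H)$ given by
\[
(v,h)\,\delta_g=\e\big(t\,v_i(hg)\big)\,\delta_{hg},\qquad(v,h)\in\Gamma .
\]
The same formula, with $v$ and $h$ reduced modulo $H_k$, defines a representation $\rho_k$ on $\ell^2(F_k)$ which belongs to the family \eqref{eq:family}. A linear combination of elements $u_\gamma(u_m-1)$, with $\gamma\in\Gamma$ and $m\in M$, acts on $\ell^2(H)$ by a matrix with finitely many nonzero entries. For large $k$ it acts on $\ell^2(F_k)$ by the same matrix. Hence $\rho_k\to\pi_{x_t}$ spectrally. By Proposition~\ref{prop:normal}(a) and Lemma~\ref{lem:limit}, $\pi_{x_t}$ is free for $(\Lambda,N)$.

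By Proposition~\ref{prop:component} and Lemma~\ref{lem:topology}(c), there is a path $(y_t)_{0<t\le t_0}$ in $\Delta_N\setminus\{1\}$ with $\pi_{y_t}\cong\pi_{x_t}$. For $n\in N$ we have $u_n-1\in J$, and so
\[
\sup_q|y_t(qn)-1|=\|\pi_{x_t}(u_n-1)\|\to0\quad\text{as }t\to0 .
\]
Thus $y_t\in\Omega_N$. By Lemma~\ref{lem:topology} and Proposition~\ref{prop:component}, both $\Omega_M/H$ and $\Omega_N/Q$ are the path component $\mathcal X$ of $\pi_{x_{t_0}}$. Taking $x_{t_0}$ and $y_{t_0}$ as base points, we get two extensions
\[
1\to M^*\to\pi_1(\mathcal X)\to H\to1,\qquad1\to N^*\to\pi_1(\mathcal X)\to Q\to1,
\]
which induce the natural module structures on $M^*$ and $N^*$.

We know that $M^*\neq0$. Suppose that $N^*=0$. Then every loop in $\mathcal X$ lifts to a path in $V_N\setminus\{0\}$ from some $v$ to some $qv$. By scaling this path we can deform the loop, within $\mathcal X$, until any given element of $J$ has small norm at all of its points. Apply this to the element $u_m-1$ and to the image of a loop in $\Omega_M$ along which $x(m)$ has nonzero winding number, where $m\in M$. The deformation lifts to a homotopy of loops in $\Omega_M$. Each of these loops contains a point with $x(m)=-1$, where $u_m-1$ has norm $2$. This contradiction shows that $N^*\neq0$.

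Finally, $N^*$ contains every abelian normal subgroup $B$ of $\pi_1(\mathcal X)$. To see this, let $q\in Q$ be the image of an element of $B$ and let $0\neq f\in N^*$. Then $(q-1)f\in B$, and hence $(q-1)^2f=0$. If $q\ne1$, then $q$ has infinite order, so $q-1$ is injective on $N^*$ by the finite support condition. Therefore $q=1$. The same argument applies to $M^*$, and we conclude that $M^*=N^*$.
\end{proof}

From now on we identify $Q$ with $H$ and write $L=M^*=N^*$.

\begin{proposition}\label{prop:module}
There is a subgroup $N_0\subset N$, normal in $\Lambda$, such that $N/N_0\cong M$ as $H$-modules. Thus $\Lambda/N_0$ is an extension of $H$ by the module $M$. If $\Lambda/N_0\cong\Gamma$, then $N_0$ is trivial.
\end{proposition}

\begin{proof}
Evaluation gives module maps from $M$ and $N$ to $\Hom(L,\Z)$. The first is injective, and we regard it as an inclusion. Let $\bar N$ be the image of the second and let $N_0$ be its kernel. We must show that $\bar N=M$. The last assertion then follows from Lemma~\ref{lem:hopf}, applied to $A=C^*(\Lambda)\to C^*(\Lambda/N_0)\cong A$.

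Let $(P,P')$ be one of the pairs $(M,\bar N)$ and $(\bar N,M)$. We write $f(\xi)$ for the pairing of $f\in L$ with $\xi\in\Hom(L,\Z)$. Fix a nontrivial square $h_0\in H$.

\textbf{Claim.} If $\xi_1,\xi_2,\xi_3\in P$, $f_1\in(h_0-1)L$ and $f_2\in L$, then the functional
\begin{equation}\label{eq:functional}
f_3\longmapsto\sum_{h\in H}\det\big(f_i(h\xi_j)\big)_{i,j}
\end{equation}
on $L$ belongs to $P'$.

Let us first use the claim to prove that $m_0\in P$ implies $P\subset P'$. This gives $M\subset\bar N$ and then $\bar N\subset M$.

For $\xi\in P$ the set $\supp\xi=\{h:(h\ep_i)(\xi)\neq0\text{ for some }i\}$ is finite, and $\supp(g\xi)=g\supp\xi$. On $M$ this is the usual support. By (A3), $h_0^{-1}m_0-m_0$ is nonzero modulo every prime, so there is $f_1\in(h_0-1)L$ with $f_1(m_0)=1$. Fix $\xi\in P$ and consider the finite sets
\[
S=\{h:f_1(hm_0)\neq0\text{ or }f_1(h\xi)\neq0\}\ni1,\qquad T=\supp m_0\cup\supp\xi .
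\]
There is $a\in H$ with $SaT\cap Sa^{-1}T=\emptyset$. Indeed, if this fails for $a$, then $a=ua^{-1}v$ with $u\in S^{-1}S$ and $v\in TT^{-1}$, so that $(u^{-1}a)^2=u^{-1}v$. The set $R_c$ of square roots of an element $c$ is null for any left invariant mean on $H$. This is clear for $R_1=\{1\}$, and for $c\ne1$ the translates $c^jR_c\subset R_{c^{2j+1}}$ are pairwise disjoint. So finitely many translates of such sets cannot cover $H$.

Having fixed $a$, we avoid finitely many elements and choose $b\in H$ with
\begin{equation}\label{eq:disjoint}
SaT\cap SgT=\emptyset\quad\text{for }g\in\{a^{-1},\ b,\ b^{-1},\ a^{-1}b,\ b^{-1}a\}.
\end{equation}
By (A3) there is an integer combination $f_2$ of the functionals $h\ep_i$, $h\in SaT$, such that $f_2(am_0)=1$ and $f_2(ham_0)=0$ for $h\in S\setminus\{1\}$. Put
\[
(a_1,a_2,a_3)=(1,a,b),\qquad(\xi_1,\xi_2,\xi_3)=(m_0,\,am_0,\,b\xi).
\]
The sum in \eqref{eq:functional} consists of terms $\pm f_1(h\xi_i)f_2(h\xi_j)f_3(h\xi_l)$ with $\{i,j,l\}=\{1,2,3\}$. If $f_1(h\xi_i)\neq0$, then $h\in Sa_i^{-1}$, and so $h\xi_j$ is supported in $Sa_i^{-1}a_jT$. By \eqref{eq:disjoint}, a nonzero term must have $(i,j)=(1,2)$, and then $h=1$ by the choice of $f_2$. Hence the functional \eqref{eq:functional} is $b\xi$. It follows that $\xi\in P'$.

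It remains to verify the claim. We do this for $(P,P')=(M,\bar N)$; the other case follows by exchanging the roles of the two groups. Let $\kappa\in K_1(J)$ be the class given by Lemma~\ref{lem:index}(a) for $\Gamma$ and $\xi_1,\xi_2,\xi_3$. Given $f_3\in L$, Lemma~\ref{lem:topology} provides a based map $x\colon\T^3\to\Omega_M$ with winding numbers $f_1,f_2,f_3$. By Proposition~\ref{prop:quotient}, its projection to $\mathcal X$ lifts to a map $y\colon\T^3\to\Omega_N$ with the same winding numbers.

The representations $\pi_{x(s)}$ and $\pi_{y(s)}$ of $J$ are irreducible and equivalent for each $s$. Thus the $C(\T^3)$-linear extensions $C(\T^3,J)\to C(\T^3,\K)$ of $\Pi_x$ and $\Pi_y$ are surjective and have the same kernel. They differ by a $C(\T^3)$-linear automorphism of $C(\T^3,\K)$. Such an automorphism acts on $K$-theory as multiplication by a line bundle, and therefore fixes $\beta$. Since $(\Pi_x)_*\kappa$ is a multiple of $\beta$, we obtain
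\[
\sum_{h\in H}\det\big(f_i(h\xi_j)\big)=\langle\kappa\mid f_1,f_2,f_3\rangle_\Gamma=\langle\kappa\mid f_1,f_2,f_3\rangle_\Lambda .
\]
By \eqref{eq:flat}, $f_1$ is flat for $\Lambda$. By Lemma~\ref{lem:index}(b), the right hand side equals $f_3(n)$ for some $n\in N$ which does not depend on $f_3$.
\end{proof}

\begin{theorem}\label{thm:wreath}
Let $H$ be a finitely generated, torsion free, residually finite amenable group. Suppose that $H$ is virtually polycyclic or that $H^2(H,\Z[H])=0$. Then $\Z^d\wr H$ is $C^*$-superrigid for every $d\geq1$.
\end{theorem}

\begin{proof}
For trivial $H$ this is contained in \cite{Sch}, so assume $H\neq1$. A torsion free virtually polycyclic group is a Poincar\'e duality group whose dimension is its Hirsch length \cite[VIII.10]{Bro}. It satisfies $H^2(H,\Z[H])=0$ unless it is virtually $\Z^2$. Hence (A1)--(A3) hold for $\Gamma=\Z^d\wr H$, with $M=\Z[H]^d$ and $m_0$ a basis vector. Let $\Lambda$ be as above. By Proposition~\ref{prop:module} it suffices to show that the extension $\bar\Lambda=\Lambda/N_0$ of $H$ by $\Z[H]^d$ splits. This is automatic if $H^2(H,\Z[H])=0$.

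Suppose that $H$ is virtually $\Z^2$ and that the extension does not split. Then $H$ is $\Z^2$ or the Klein bottle group $\langle a,t\mid tat^{-1}=a^{-1}\rangle$. A normal subgroup of the latter which is not contained in $\langle a,t^2\rangle$ contains $a^2$. So for large $k$ both $H_k$ and $Q_k=\Lambda_k/N$ are isomorphic to $\Z^2$. We consider only such $k$ and put $n=|F_k|$. By Proposition~\ref{prop:normal},
\[
b_1(\Lambda_k)=b_1(\Gamma_k)=dn+2 .
\]
The group $H^2(H,M)\cong\Z^d$ is torsion free, so the class of $\bar\Lambda$ has nonzero restriction to $H^2(Q_k,M)\cong M_{Q_k}\cong\Z^{dn}$. This restriction is represented by the commutator of lifts of two generators of $Q_k$. Hence $b_1(\Lambda_k/N_0)=dn+1$.

It follows that the image of $N_0$ in $\Lambda_k^{\ab}\otimes\Q$ has rank one. The kernels of the maps $N_0\to\Lambda_k^{\ab}\otimes\Q$ decrease with $k$ and have torsion free quotients of rank one, so they are all equal. By Proposition~\ref{prop:normal}(b) they are trivial. Thus $N_0$ is a nontrivial normal subgroup of $\Lambda$ which is centralized by $\Lambda_k$. The sum over a nontrivial conjugacy class in $N_0$ is then a nonscalar central element of $A$. This is impossible, since $\Gamma$ is icc.
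\end{proof}

Suppose that $H$ has a subnormal subgroup $B\cong\Z^3$. Then $H^i(B,\Z[H])=0$ for $i\leq2$. Repeated use of the Lyndon--Hochschild--Serre spectral sequence gives $H^i(H,\Z[H])=0$ for $i\leq2$. In particular, Theorem~\ref{thm:wreath} applies to $H\times\Z^3$ without any cohomological assumption on $H$.

\begin{corollary}\label{cor:retract}
Every finitely generated, torsion free, residually finite amenable group $H$ is a retract of a $C^*$-superrigid icc group with the same four properties, namely $\Z\wr(H\times\Z^3)$.
\end{corollary}

\begin{example}
The groups $\Z^d\wr\Z^r$ are $C^*$-superrigid for all $d,r\geq1$. So are the iterated wreath products $\Z\wr(\Z\wr(\cdots\wr\Z))$, since $\Z\wr H$ has a subnormal copy of $\Z^3$ whenever $H$ is infinite.

To obtain uncountably many examples, we use the two-generator group of Hall \cite{Hall}. It is generated by $t$ and $a_i$, $i\in\Z$, subject to the relations that $ta_it^{-1}=a_{i+1}$ and that $[a_i,a_j]=c_{j-i}$ is central. Its center is free abelian on $c_1,c_2,\dots$. For $E\subset\N$ let $H_E$ be the quotient by those $c_j$ for which the $2$-adic valuation of $j$ lies in $E$. This group is torsion free and solvable. Reducing the indices modulo $2^r$ gives polycyclic quotients which separate its points, so it is residually finite. A countable group admits only countably many homomorphisms from a given finitely generated group. Therefore the groups $H_E$, and then also the groups $\Z\wr(H_E\times\Z^3)$, fall into continuum many isomorphism classes. The latter are finitely generated, torsion free, solvable, icc and $C^*$-superrigid.
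\end{example}

\section{Free Solvable Groups}\label{sec:solvable}

Let $F$ be the free group on $x_1,\dots,x_d$, let $R\subset F$ be a normal subgroup and let $H=F/R$. Denote the augmentation ideal of $\Z[H]$ by $I$. There is an exact sequence of $H$-modules
\begin{equation}\label{eq:relation}
0\to R/[R,R]\to\Z[H]^d\xrightarrow{\ \partial\ }I\to0,\qquad\partial v=\sum_iv_i(x_i-1),
\end{equation}
see \cite[II.5]{Bro}. The Magnus embedding \cite{Mag} identifies $F/[R,R]$ with the subgroup $\{(v,h):\partial v=h-1\}$ of $\Z^d\wr H$.

\begin{theorem}\label{thm:magnus}
Suppose that $1\neq R\subset[F,F]$ and that $H=F/R$ is left orderable, residually finite and amenable. If $H^2(H,\Z[H])=0$ or $H\cong\Z^2$, then $F/[R,R]$ is $C^*$-superrigid.
\end{theorem}

\begin{proof}
Let $\Gamma=F/[R,R]$, so that $M=R/[R,R]=\ker\partial\neq0$. Conditions (A1) and (A2) are clear. Since $I$ is torsion free, $M$ contains an element $m_0$ with coprime coefficients. The group ring of a left orderable group over a field is a domain, so $m_0$ satisfies (A3). Let $\Lambda$ and $N_0$ be as in Proposition~\ref{prop:module}. It suffices to show that $\Lambda/N_0\cong\Gamma$.

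The class $\gamma$ of the extension $\Gamma$ generates $H^2(H,M)$. If $H\cong\Z^2$, then $d=2$, the module $M$ is free on $[x_1,x_2]$, and $\gamma$ is the class of this element in $H^2(H,M)\cong M_H\cong\Z$. In the other case, note that $H$ is amenable and maps onto $\Z^d$ with $d\geq2$. So it has one end, and $H^1(H,\Z[H])=0$. The connecting maps
\[
\Z=H^0(H,\Z)\to H^1(H,I)\to H^2(H,M)
\]
for $0\to I\to\Z[H]\to\Z\to0$ and for \eqref{eq:relation} are therefore surjective. By the description of $\Gamma$ above, their composition sends $1$ to $\gamma$.

Thus the class of $\Lambda/N_0$ is $l\gamma$ for some integer $l$. Suppose that a prime $p$ divides $l$. Then the class vanishes in $H^2(H,M/pM)$, so $\Lambda$ maps onto $(M/pM)\rtimes H$. The abelianization of this group is
\[
R/[F,R]R^p\times\Z^d .
\]
The first factor is nontrivial. Otherwise $R$ would lie in every term of the lower $p$-central series of $F$, and these terms have trivial intersection. On the other hand, $\widehat\Lambda$ is homeomorphic to $\widehat\Gamma\cong\T^d$, and so $\Lambda^{\ab}\cong H^1(\T^d;\Z)\cong\Z^d$. This is a contradiction. Hence $l=\pm1$ and $\Lambda/N_0\cong\Gamma$.
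\end{proof}

\begin{corollary}\label{cor:solvable}
The free solvable group $S_{d,n}=F/F^{(n)}$ of finite rank $d$ and derived length $n$ is $C^*$-superrigid for all $d,n\geq1$.
\end{corollary}

\begin{proof}
If $d=1$ or $n=1$, the group is free abelian and \cite{Sch} applies. Otherwise take $R=F^{(n-1)}$, so that $H=S_{d,n-1}$. This group is left orderable and residually finite, by induction using the Magnus embedding. The last nontrivial term of its derived series is free abelian, of rank $d$ if $n=2$ and of infinite rank if $n>2$. So either $H\cong\Z^2$, or $H$ has a subnormal copy of $\Z^3$ and $H^2(H,\Z[H])=0$. In both cases Theorem~\ref{thm:magnus} applies.
\end{proof}

\end{document}
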